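\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\rhobar}{{\overline{\rho}}}
\newcommand{\BF}{\mathbf{F}}
\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\BQ}{\mathbf{Q}}
\newcommand{\Fbar}{\overline{\mathbf{F}}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}_\ell}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\git}{/\!/}
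\newcommand{\hatotimes}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Deformation rings of arithmetic fundamental groups\\
{\small (Flatness without irreducibility)}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth affine curve over a finite field of characteristic $p$, let
$\ell\neq p$ be odd, and let $G$ be a split reductive group such that
$\ell\nmid|\pi_1(G_{\rm der})|$. We show that the pseudodeformation ring of
\emph{every} mod $\ell$ representation of $\pi_1(X)$ in $G$ is flat over
$\BZ_\ell$ and reduced, and we compute its dimension. For $\ell=2$ we deduce the
same from de Jong's conjecture. This extends the finite flatness theorems of de
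Jong and of B\"ockle and Khare, which concern irreducible representations. The
curve has to be affine: for every $\ell$ we find $\ell$-torsion in the ring
attached to $\SL_\ell$ and an elliptic curve.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a finite field $k$ of characteristic $p$, a smooth geometrically connected
curve $X$ over $k$, and a prime $\ell\neq p$. Write $\overline X=X\otimes_k\overline k$.
Let $\CO$ be the ring of integers of a finite extension of $\BQ_\ell$, with
uniformizer $\varpi$ and residue field $\BF$. Deformations of mod $\ell$
representations of $\pi_1(X)$ are controlled by the following statement.

\begin{conj}[\cite{dJ}]\label{conj}
If $L$ is a local field of characteristic $\ell$, then $\pi_1(\overline X)$ has
finite image under every continuous representation $\pi_1(X)\to\GL_n(L)$.
\end{conj}

This was proved by de Jong for $n\le2$, and by Gaitsgory \cite{Ga} for
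$\ell\geq3$. Suppose that $\rhobar:\pi_1(X)\to\GL_n(\BF)$ is absolutely
irreducible on $\pi_1(\overline X)$ and that $\ell\nmid n$. De Jong showed that
the conjecture makes the deformation ring $R^\eta_X$, with fixed determinant
$\eta$, finite and flat over $\BZ_\ell$. B\"ockle and Khare \cite{BK} reached
this conclusion by the Taylor--Wiles method when $\rhobar$ has image
$\SL_n(\BF)$, the field $\BF$ is not too small, and $\rhobar$ is tame and
absolutely irreducible at some point at infinity. Their curve is therefore affine.

Our aim is to remove all hypotheses on $\rhobar$. Let $G$ be a split connected
reductive group over $\CO$. Following V.~Lafforgue \cite{VL}, a
\emph{pseudocharacter} of a group $\Pi$ over an $\CO$-algebra $\Lambda$ is a
family of algebra homomorphisms
$$\Theta_\gamma:\CO[G^n]^G\to\Lambda\qquad(n\geq1,\ \gamma\in\Pi^n)$$
compatible with the substitution of words. It is continuous if every function
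$\gamma\mapsto\Theta_\gamma(f)$ is. A representation $\rho$ has the
pseudocharacter $\Theta_\gamma(f)=f(\rho(\gamma))$.

Given a continuous $\rhobar:\pi_1(X)\to G(\BF)$, a \emph{deformation} is a
continuous lift of its pseudocharacter to a local $\CO$-algebra of finite length
with residue field $\BF$. Deformations are classified by a complete local ring
$R_X=R_X(\rhobar)$, cf.\ \cite{Qu}. If $G=\SL_n$ and $\rhobar$ is absolutely
irreducible, then $R_X$ is the ring $R_X^\eta$ with $\eta=1$, by \cite{Ch,EM}.

\subsection{Results}

Let $d(\rhobar)$ be the dimension of a maximal torus in the centralizer in
$G_{\Fbar}$ of the semisimplification of $\rhobar$. For $\GL_n$ this is the
length of $\rhobar\otimes\Fbar$.

\begin{theorem}\label{main}
Let $X$ be affine and let $\rhobar:\pi_1(X)\to G(\BF)$ be any continuous
representation. Assume that
\begin{itemize}
\item[(i)] $\ell$ does not divide the order of $\pi_1(G_{\rm der})$, and
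\item[(ii)] either $\ell\geq3$, or $G\subset\GL_N$ and Conjecture~\ref{conj} holds
in ranks $n\le N$ for the constant field extensions of $X$.
\end{itemize}
Then $R_X$ is flat over $\CO$ and reduced, and $\dim R_X=1+d(\rhobar)$. For each
closed point $v\in X$, evaluation at $\Frob_v$ makes $R_X$ a finite module over
the completed local ring of $G\git G$ at $\rhobar(\Frob_v)$.
\end{theorem}

So $R_X$ is finite flat over $\BZ_\ell$ exactly when $d(\rhobar)=0$. For odd
$\ell$ the theorem is unconditional for $\GL_n$, $\SL_n$, all symplectic and
special orthogonal groups, and all simply connected groups, including the bad
primes of the exceptional ones. One consequence is that identities pass from
$\ell$-adic to torsion local systems.

\begin{cor}\label{identities}
Let $X$, $G$, $\ell$ be as in the theorem, and let $f\in\CO[G^n]^G$ and
$\gamma\in\pi_1(X)^n$. Suppose $f(\rho(\gamma))=0$ for all continuous
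$\rho:\pi_1(X)\to G(\Qbar)$. Then the same holds for all continuous
$\rho:\pi_1(X)\to G(\Lambda)$, where $\Lambda$ is any $\CO$-algebra of finite length.
\end{cor}

\begin{proof}[Proof of the corollary]
We may assume that $\Lambda$ is local and, enlarging $\CO$, that its residue field
is $\BF$. Every $\Qbar$-point of $R_X$ comes from a continuous representation
\cite[Thm.~A]{Qu}. So the universal element $\Theta_\gamma(f)\in R_X$ vanishes at
all closed points of the Jacobson ring $R_X[1/\ell]$. As $R_X$ is flat and
reduced, this element is zero.
\end{proof}

One would like to have Theorem~\ref{main} for all smooth curves. This is false at
every prime.

\begin{theorem}\label{counter}
For all primes $\ell\ne p$ there is an elliptic curve $X$ over a finite field of
characteristic $p$ with the following property. For $G=\SL_\ell$ over $\BZ_\ell$
and trivial $\rhobar$, the ring $R_X$ has non-zero $\ell$-torsion.
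\end{theorem}

\subsection{On the proof, the hypotheses and related works}

\noindent{\bf On the proof of Theorem~\ref{main}:}

In the irreducible case $R_X$ is the ring of Frobenius fixed points on a smooth
formal scheme. The fixed point is isolated, so its equations form a regular
sequence, and flatness follows. In general the smooth object is a stack
$[V/G]$. The fixed point is isolated only on the singular quotient $V\git G$, and
the equations on $V$ need not form a regular sequence.

In Section~\ref{galois} we write $R_X$ as a completion of $H_0(C_\bullet)$, for
an explicit complex $C_\bullet$ of flat $\CO$-modules. In Section~\ref{homology}
we show that $C_\bullet/\varpi$ has no higher homology. This complex computes the
Frobenius-twisted Hochschild homology of a category of perfect complexes on
$[V/G]$. The main step is to construct, with the wonderful compactification, a
Frobenius-stable \emph{coherent} submodule of the diagonal which acts as the
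identity on a prescribed vector bundle. It yields a formula
$\xi=\sum_j\langle\xi,a_j\rangle b_j$ for any homology class $\xi$, with $a_j,b_j$
of degree zero. This forces $\xi=0$ in positive degree.

\bigskip
\noindent{\bf Remarks on the hypotheses:}

1. Condition (i) enters only in Lemma~\ref{generation}. We do not know whether it
is necessary.

2. Condition (ii) enters only in Lemma~\ref{isolated}. For $\ell=2$ the theorem is
unconditional for $\GL_2$ and $\SL_2$. We prove no new case of
Conjecture~\ref{conj}.

3. Theorem~\ref{counter} leaves open whether $R_X$ is flat when $X$ is projective
and $G=\GL_n$.

\bigskip
\noindent{\bf Comparison to other works:}

De Jong's argument is extended in \cite[\S5]{BHKT} to irreducible representations
in semisimple groups, for $\ell$ of very good characteristic. Luo \cite{Lu} shows,
for odd $\ell$, that semisimple representations in $\GL_n(\BF)$ lift to
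characteristic zero, so that $R_X[1/\ell]\neq0$. He also shows that non-semisimple
ones need not lift. Thus framed deformation rings are not flat in general.

The closest work is that of Gaitsgory, Lin and Reeves \cite{GLR}. They prove that
the excursion algebra with $\Qbar$-coefficients is discrete, reduced, normal and
finite over each local Hecke algebra. Theorem~\ref{main} is an integral form of
this for affine curves. Proposition~\ref{generic} below is their result, which we
reprove in our notation. It rests on weights, and so gives no information on
torsion. For local fields the integral theory is in \cite[Ch.~VIII]{FS}; there
the space of parameters is itself a flat complete intersection. We use the
modular representation theory of that chapter.

The formula for $\xi$ is modelled on the duality for Hochschild homology of smooth
proper dg categories \cite{Sh,Po}. Passing to finitely many vector bundles was
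suggested by the noncommutative resolutions of \cite{SV}, which are constructed in
characteristic zero. Kernels obtained by compactifying a group action appear in
\cite{BDF}.

\section{Galois deformations}\label{galois}

We fix a closed embedding $G\subset\GL_N$, and write $g\cdot y$ for the
conjugation action on $G^m$. An $\ell'$-element of a profinite group is an element
of pro-order prime to $\ell$.

\subsection{On pseudocharacters}

We need the following standard facts.
\begin{itemize}
\item[(I1)] The algebra $\CO[G^m]^G$ is finitely generated, and
$(\CO[G^m]\otimes E)^G$ is finite over it for every finite $G$-module $E$. The map
$G^m\to G^m\git G$ is onto \cite{Se}. Also $H^i(G,\CO[G^m])=0$ for $i>0$, so the
invariants commute with base change \cite[\S2]{Qu}.
\item[(I2)] Over an algebraically closed field, pseudocharacters correspond
bijectively to conjugacy classes of completely reducible representations
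\cite[Thm.~A]{Qu}. Complete reducibility passes to normal subgroups. For a
subgroup of a Levi subgroup $M$ it means the same in $M$ and in $G$ \cite{BMR}.
\item[(I3)] Let $K\supset\BF$ be a field and $y\in G(K)^m$. If all words in $y$
have eigenvalues algebraic over $\BF$, then $f(y)$ is algebraic over $\BF$ for all
$f\in\BF[G^m]^G$. Indeed $G^m\git G\to\GL_N^m\git\GL_N$ is finite \cite{Ma}, and
the coefficients of the characteristic polynomials of words generate the
functions on the target \cite{Do}.
\end{itemize}

Let $F_m$ be the free group of rank $m$ and $\widehat F_m$ its profinite
completion. View $\bar x\in G(\BF)^m$ as a representation of $\widehat F_m$. Let
$\widehat R$ be the completion of $\CO[G^m]^G$ at the point defined by $\bar x$,
and put
$$B=\CO[G^m]\otimes_{\CO[G^m]^G}\widehat R,\qquad\text{so that }B^G=\widehat R.$$

\begin{lemma}\label{taut}
The tautological representation of $F_m$ extends to $x:\widehat F_m\to G(B)$,
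whose matrix entries are continuous functions into a finitely generated
$\widehat R$-submodule of $B$. It kills the $\ell'$-elements of $\ker\bar x$.
\end{lemma}

\begin{proof}
The ring $\CE=M_N(B)^G$ contains $x(F_m)$. By (I1) it is finite over $\widehat R$,
hence profinite. So $x$ extends to $\widehat F_m\to\CE^*$. By continuity $x(w)$
satisfies the equations of $G$, and its characteristic polynomial lies in
$\widehat R[Y]$ and reduces to that of $\bar x(w)$. If $\bar x(w)=1$, then
$x(w)-1$ is topologically nilpotent in $\CE$ by Cayley--Hamilton. Hence $x(w)$
generates a pro-$\ell$ group.
\end{proof}

A pseudocharacter of $F_m$ is the same as a homomorphism on $\CO[G^m]^G$. So the
deformations $\Theta$ of $\bar x$ correspond to the local homomorphisms
$\theta:\widehat R\to\Lambda$, by the rule
\begin{equation}\label{free}
\Theta_{(w_1,\dots,w_n)}(f)=\theta\big(f(x(w_1),\dots,x(w_n))\big)
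\qquad(w_i\in\widehat F_m).
\end{equation}

Let $\Gamma$ be the quotient of $\pi_1(\overline X)$ by the closed subgroup
generated by the $\ell'$-elements of $\pi_1(\overline X)\cap\ker\rhobar$. It is an
extension of a finite group by the pro-$\ell$ fundamental group of a curve over
$\overline k$. Hence it is topologically finitely generated. Choose a lift
$t\in\pi_1(X)$ of the arithmetic Frobenius of $k$. It defines a quotient
$\Gamma\rtimes\widehat\BZ$ of $\pi_1(X)$, with dense subgroup $W=\Gamma\rtimes\BZ$.

\emph{Every deformation of $\rhobar$ factors through $\Gamma\rtimes\widehat\BZ$.}
To see this, let $\gamma\in\pi_1(X)^n$ and let $h\in\ker\rhobar$ be an
$\ell'$-element. Pull back along the map $\widehat F_{n+1}\to\pi_1(X)$ given by
$(\gamma,h)$. The $\ell'$-part of the last generator maps to $h$, and it is killed
by $x$. By (\ref{free}), multiplying an entry of $\gamma$ by $h$ does not change
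$\Theta_\gamma$.

\subsection{A presentation of $R_X$}\label{pres}

\emph{For the rest of this section $X$ is affine.} Choose topological generators
$\gamma_1,\dots,\gamma_r$ of $\Gamma$, and form $\widehat R$, $B$, $x$ for
$\bar x=(\rhobar(\gamma_i))_i$. Let $\widetilde\Gamma$ be the quotient of
$\widehat F_r$ by the closed subgroup generated by the $\ell'$-elements of
$\ker\bar x$. Then $x$ factors through $\widetilde\Gamma$, and the surjection
$\pi:\widetilde\Gamma\to\Gamma$ has pro-$\ell$ kernel.

As $X$ is affine, $\mathrm{cd}_\ell\,\pi_1(\overline X)\le1$. So
$\pi_1(\overline X)\to\Gamma$ lifts to $\widetilde\Gamma$. The lift kills the
$\ell'$-elements of $\ker\rhobar$, since it sends them into a pro-$\ell$ group. We
obtain a section $s:\Gamma\to\widetilde\Gamma$ of $\pi$.

Let $u$ be a continuous endomorphism of $\widetilde\Gamma$ such that
$\bar x\circ u$ is conjugate to $\bar x$. There is a unique $G$-equivariant
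endomorphism $u_*$ of $B$, local on $\widehat R$, with $u_*\circ x=x\circ u$.
Indeed, this formula on the generators defines $u_*$ on $\CO[G^r]$, and the rest
follows by continuity. Clearly $(uu')_*=u_*u'_*$. Put
$$\epsilon=(s\pi)_*,\qquad A=\epsilon(B),\qquad R=A^G,\qquad
\Phi=(s\circ\Ad(t)\circ\pi)_*|_A .$$
Then $A$ is an equivariant retract of $B$, and $\Phi$ is an equivariant
automorphism of $A$. The ring $R$ is complete, local and noetherian. The map
$V=\Spec A\to\Spec R$ is of finite type and onto, because this holds for $B$.
Through $x\circ s:\Gamma\to G(A)$, a point $y$ of $V$ is a representation of
$\Gamma$, and $\Phi y=y\circ\Ad(t)$.

Let
\begin{equation}\label{complex}
C_n=\big(A^{\otimes(n+1)}\otimes\CO[G]\big)^G
\end{equation}
be the ring of invariant functions $f(y_0,\dots,y_n,g)$. These rings form a
simplicial ring. For $i<n$ the face $d_i:C_n\to C_{n-1}$ repeats the variable
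$y_i$, and
$$(d_nf)(y_0,\dots,y_{n-1},g)=f(y_0,\dots,y_{n-1},\,g^{-1}\cdot\Phi y_0,\,g).$$
We use the differential $\sum(-1)^id_i$. The group $\CH=H_0(C_\bullet)$ is a
quotient ring of $C_0$.

\begin{prop}\label{presentation}
The ring $\CH$ carries a pseudocharacter of $W$, and $R_X$ is the completion of
$\CH$ at the maximal ideal defined by $\rhobar$.
\end{prop}

\begin{proof}
Let $w_1,\dots,w_n$ lie in the free product $\Gamma*\langle t\rangle$, and let
$f\in\CO[G^n]^G$. Substituting $y(\gamma)$ for each letter $\gamma\in\Gamma$, and
$g$ for $t$, gives an element $f(w_1,\dots,w_n)\in C_0$. Now single out one letter
$\gamma$. Evaluate it at $y_1$ and all other letters at $y_0$. This gives an
element of $C_1$. Its first face is $f(w_1,\dots,w_n)$, and its second face
results from replacing $\gamma$ by the word $t^{-1}\,(\Ad(t)\gamma)\,t$. So the
class of $f(w_1,\dots,w_n)$ in $\CH$ depends only on the images of the $w_i$ in
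$W$. This defines the pseudocharacter.

Let $\theta:\CH\to\Lambda$ lift the point defined by $\rhobar$. By (\ref{free}),
its restriction to $\CO[G^{r+1}]^G$ defines a continuous pseudocharacter of
$\widehat F_{r+1}$. On $\widehat F_r*\langle t\rangle$ this agrees, by continuity,
with the one pulled back from $W$. By continuity again it factors through
$\Gamma\rtimes\widehat\BZ$, and so it is a deformation of $\rhobar$.

Conversely, let $\Theta$ be a deformation. The map
$\Theta_{(\gamma_1,\dots,\gamma_r,t)}$ extends uniquely to a homomorphism $\theta$
on
$$(B\otimes\CO[G])^G=\CO[G^{r+1}]^G\otimes_{\CO[G^r]^G}\widehat R$$
which is local on $\widehat R$. In the same way, a homomorphism
$(B\otimes B\otimes\CO[G])^G\to\Lambda$ which is local on both copies of
$\widehat R$ is determined by its restriction to $\CO[G^{2r+1}]^G$. As $\Theta$ is
defined on $\Gamma\rtimes\widehat\BZ$, comparing these restrictions gives
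$\theta\epsilon=\theta$ and $\theta d_0=\theta d_1$. So $\theta$ factors through
$\CH$. The two constructions are inverse to each other.
\end{proof}

\subsection{The two fibres}

In this subsection we assume condition (ii) of Theorem~\ref{main}. Put
$R_\Phi=R/(\Phi f-f:f\in R)$. The map $R\to\CH$ factors through $R_\Phi$. The next
lemma follows de Jong's argument in \cite[\S3]{dJ}.

\begin{lemma}\label{isolated}
The ring $R_\Phi$ is finite over $\CO$.
\end{lemma}

\begin{proof}
Otherwise there is a $\Phi$-invariant local homomorphism $R\to\BF'[[z]]$, with
$\BF'$ finite, whose image is not contained in $\BF'$. It extends to a point
$y\in V(L)$ over a local field $L$. The continuous representations $y$ and
$\Phi y$ of $\Gamma$ in $\GL_N(L)$ have the same characteristic polynomials.
Enlarge $L$ so that their constituents are absolutely irreducible. Then $\Ad(t)$
permutes these constituents.

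For each constituent $\sigma$ we get $\sigma\circ\Ad(t^m)=h\sigma h^{-1}$ with some
$m>0$. Enlarging $L$ again, we may take $\det h=1$. Since $h$ normalizes the order
spanned by $\sigma(\Gamma)$, it lies in a compact group. So $\sigma$ extends
continuously to $\Gamma\rtimes m\widehat\BZ$. By Conjecture~\ref{conj}, the group
$\sigma(\Gamma)$ is finite. Now (I3) shows that $\CO[G^r]^G$ maps into $\BF'$. Its
image in $R$ is dense, which is a contradiction.
\end{proof}

It follows that $\CO[G^r]^G\to R_\Phi$ is onto. So $\CH$ is a quotient of
$\CO[G^{r+1}]^G$, and in particular it is of finite type over $\CO$.

\begin{prop}\label{special}
Evaluation at $\Frob_v$ makes $\CH/\varpi$ finite over $\BF[G]^G$. The dimension
of $\CH/\varpi$ at $\rhobar$ is $d(\rhobar)$.
\end{prop}

\begin{proof}
Consider a generic point of $\Spec(\CH\otimes\Fbar)$, with values in an
algebraically closed field $K$. By (I2) it comes from a completely reducible
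$\rho:W\to G(K)$. By Lemma~\ref{isolated} and (I2), the restriction $\rho|_\Gamma$
is conjugate to the semisimplification of $\rhobar|_\Gamma$. In particular it has
finite image.

Hence some power $\rho(t)^m$ centralizes $\rho(W)$ and generates a dense subgroup
of a torus $S$. Choose $z_0\in S(K)$ with $z_0^m=\rho(t)^m$. Then
$\rho_0=\rho\,z_0^{-\deg}$ has finite image and is completely reducible in
$M=Z_G(S)$. Apply (I3) and (I2) to $M$. After conjugation, both $S$ and $\rho_0$
are defined over $\Fbar$.

The twists $\rho_0z^{\deg}$, for $z\in S$, define a morphism
$S\to\Spec(\CH\otimes\Fbar)$. Its composite with evaluation at $\Frob_v$ is finite,
because a maximal torus of $G$ is finite over $G\git G$. So the image of $S$ is
closed and irreducible, and it equals the given component. This proves the first
assertion.

Suppose the component contains $\rhobar$. Then a semisimplification of $\rhobar$
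lies in $M$, and so $\dim S\le d(\rhobar)$. Conversely, twisting the
semisimplification by a maximal torus of its centralizer gives a family of
dimension $d(\rhobar)$ through $\rhobar$.
\end{proof}

\begin{prop}[cf.\ \cite{GLR}]\label{generic}
The ring $\CH\otimes_\CO\Qbar$ is reduced.
\end{prop}

\begin{proof}
Put $V_\Phi=\Spec(A\otimes_RR_\Phi\otimes_\CO\Qbar)$, a closed subscheme of $G^r$.
Let $Y\subset V_\Phi\times G$ be defined by $g\cdot y=\Phi y$. Invariants are exact
in characteristic zero, so $\CH\otimes\Qbar=\Qbar[Y]^G$. The scheme $V_\Phi\git G$
is finite. We treat its points one at a time, and so assume that $V_\Phi$ has a
single closed orbit $O=G\cdot\sigma$. The Zariski closure $M$ of $\sigma(\Gamma)$
is reductive \cite{Ri}. Let $Z$ be its centralizer.

As $\Phi$ preserves $O$, there is $g_0\in N_G(M)$ with $g_0\cdot\sigma=\Phi\sigma$.
The identity component of $N_G(M)/M$ is the image of $Z^0$, and every component
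contains an element of finite order. So we can choose $g_0$ with $g_0^m\in M$ for
some $m>0$. The pair $(\sigma,g_0)$ makes $\mathfrak g=\mathrm{Lie}\,G$ a Weil
sheaf on $X$. Since $M^0$ is semisimple \cite[1.3.8]{De}, the constituents of this
sheaf have determinants of finite order. They are therefore pure of weight zero
\cite[Thm.~VII.6]{LL}. By \cite{De}, the weights of $H^1(\overline X,\mathfrak g)$
are at least $1$.

The normal space $\mathcal N$ to $O$ at $\sigma$ embeds in
$H^1(\overline X,\mathfrak g)$, and $\Psi=g_0^{-1}\circ\Phi$ acts on it as
Frobenius. So for $n\geq1$ no eigenvalue of $\Psi$ on $\Sym^n\mathcal N^*$ is a
root of unity.

Let $I\subset\Qbar[Y]$ be the ideal of $Y_0=Y\cap(O\times G)=G\times^Zg_0Z$. Then
$$(I^n/I^{n+1})^G\quad\text{is a quotient of}\quad
\big(\Sym^n\mathcal N^*\otimes\Qbar[g_0Z]\big)^Z .$$
On $Y$ we have $(\Phi y,g)=g\cdot(y,g)$. So $\Phi$, and with it $\Psi$, acts
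trivially on $\Qbar[Y]^G$. Moreover $\Psi^m$ acts trivially on $g_0Z$. Hence
$(I^n/I^{n+1})^G=0$ for $n\geq1$, and $I^G\subset\bigcap_nI^n$.

By Krull's theorem, the support of $\bigcap_nI^n$ is a closed $G$-stable set
disjoint from $Y_0$. But $Y_0$ contains all closed orbits by \cite{Ri}, as normal
subgroups of reductive groups are reductive. So $I^G=0$, and
$\Qbar[Y]^G=\Qbar[g_0Z]^Z$ is reduced.
\end{proof}

\section{Homological methods}\label{homology}

In this section everything is defined over $\BF$, and no Galois group appears.
Let $B_0=\BF[G^r]$. Let $\widehat R$ be the completion of $B_0^G$ at an
$\BF$-point, and put $B=B_0\otimes_{B_0^G}\widehat R$. Let $A$ be an equivariant
retract of $B$, so that there are $G$-algebra maps $j:A\to B$ and $q:B\to A$ with
$qj=1$. Put $R=A^G$, with maximal ideal $\fm$. Let $\Phi$ be an equivariant
automorphism of $A$, and define $C_\bullet$ as in (\ref{complex}).

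\begin{theorem}\label{vanishing}
Suppose that $\ell\nmid|\pi_1(G_{\rm der})|$ and that $R/(\Phi f-f:f\in R)$ is
artinian. Then $H_n(C_\bullet)=0$ for all $n>0$.
\end{theorem}

We keep these hypotheses throughout the section.

\subsection{Perfect complexes}

We recall some facts from \cite[II.4, II.E]{Ja} and \cite[\S VIII.5]{FS}. A
$G$-module $E$ is \emph{good} if it is the union of an ascending chain whose
quotients are direct sums of dual Weyl modules. Equivalently,
$H^{>0}(G,E\otimes\nabla)=0$ for all dual Weyl modules $\nabla$. Tensor products of
good modules are good, and $\BF[G]$ is good for $G\times G$. Thus $B_0$ is good. So
are its flat base change $B$ and the summand $A$.

A finite-dimensional module $T$ is \emph{tilting} if $T$ and $T^*$ are good. Each
dual Weyl module has a finite left resolution by tilting modules with good
kernels. Tilting modules generate the bounded derived category of
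finite-dimensional modules.

For a good $G$-algebra $A'$, let $\CC(A')$ be the thick subcategory of the derived
category of equivariant $A'$-modules generated by all $A'\otimes E$ with
$\dim E<\infty$. It is also generated by the $A'\otimes T$ with $T$ tilting, and
there are no higher $\Ext$ groups between these. So its objects are the retracts
of bounded complexes of such modules.

\begin{lemma}\label{generation}
Every finitely generated equivariant $B_0$-module $M$ lies in $\CC(B_0)$.
\end{lemma}

\begin{proof}
Fargues and Scholze prove in \cite[\S VIII.5]{FS} that, when
$\ell\nmid|\pi_1(G_{\rm der})|$, the structure sheaf of $1\in G$ lies in
$\CC(\BF[G])$ for the conjugation action. (They work over $\Fbar$; descend to a
finite extension of $\BF$ and restrict scalars.) Pull back along the flat map
$(g,h)\mapsto g^{-1}h$ and take external products. This shows that the
$B_0\otimes B_0$-module $B_0$, with the diagonal action of $G$, is a retract of a
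bounded complex with terms $B_0\otimes E_i\otimes B_0$.

Tensoring with $M$, we find that $M$ is a retract of a bounded complex with terms
$B_0\otimes(E_i\otimes M)$. This complex is a filtered union of subcomplexes with
terms $B_0\otimes E_i'$, where $\dim E_i'<\infty$. Since $M$ is finitely
generated, $\Ext^*(M,-)$ commutes with filtered unions. So $M$ is a retract of one
of the subcomplexes.
\end{proof}

Put $A^e=(A\otimes A)\otimes_{R\otimes R}(R\hatotimes R)$. The ring $B^e$ is the
analogue of $B$ for the group $G\times G$, and $A^e$ is a retract of it. Hence
$A^e$ is good, with invariants $R\hatotimes R$. We write $\CC=\CC(A)$, and
$\CC^e=\CC(A^e)$ for the group $G\times G$.

Let $M$ be a bounded complex of $A$-modules whose cohomology is killed by a power
of $\fm$. Using the first factor of $A^e$, we have
\begin{equation}\label{nocompletion}
M\otimes^L_AA^e\cong M\otimes_\BF A .
\end{equation}
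Indeed, $A^e=A\otimes_R\varinjlim(R\hatotimes A_\alpha)$, where $A_\alpha$ runs
over the finitely generated $R$-submodules of $A$. Each $R\hatotimes A_\alpha$ is a
product of copies of $R$, hence flat, and it agrees with $R\otimes A_\alpha$ modulo
every power of $\fm$.

\subsection{Approximating the diagonal}

Let $D=A\otimes\BF[G]$ be the ring of functions of $(y,g)$. Let $G\times G$ act by
$(h_1,h_2)(y,g)=(h_1\cdot y,\,h_2gh_1^{-1})$, and let $A\otimes A$ act through
$(y,\,g\cdot y)$. Then $R\otimes R$ acts through multiplication, and so $D$ is an
equivariant $A^e$-module. For $M\in\CC$ and an equivariant $A^e$-complex $Q$, put
$$M*Q=R\Gamma(G\times1,\ M\otimes^L_AQ).$$
The map $(y,g)\mapsto g\cdot y$ is a $G\times1$-torsor, and therefore $M*D=M$. The
module $D$ is not finitely generated in general. The following proposition
replaces it by one that is.

\begin{prop}\label{kernel}
Let $T$ be a finite-dimensional $G$-module. There is a finite-dimensional
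$G\times G$-submodule $U\subset\BF[G]$ such that the $A^e$-submodule $P\subset D$
generated by $U$ satisfies
\begin{itemize}
\item[(a)] $P\in\CC^e$, and
\item[(b)] $H^*(G\times1,\,T\otimes D/P)=0$.
\end{itemize}
\end{prop}

Note that $P$ is stable under $\Phi$, because $\Phi$ acts trivially on $U$.

\begin{proof}
For fixed $U$, the formation of $P\subset D$ is functorial in $A$. It also makes
sense for $B_0$, with $B_0\otimes B_0$ in place of $A^e$. Suppose (a) and (b) hold
for $B_0$. They pass to $B$ by flat base change. Then (b) passes to the retract
$A$. For (a), use derived pullback along the maps induced by $j$ and $q$. The
composite
$$P(A)=q^*j^*P(A)\longrightarrow q^*P(B)\longrightarrow P(A)$$
is the identity, so $P(A)\in\CC^e$. For $B_0$, assertion (a) is
Lemma~\ref{generation} applied to $G\times G$. It remains to prove (b) for $B_0$.

\smallskip
\emph{The compactification.} Let $\overline G$ be the wonderful compactification of
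$G_{\rm ad}$ \cite[\S6.1]{BrKu}. It is a smooth projective $G\times G$-variety.
Its boundary divisors $\partial_i$ are indexed by the simple roots $\alpha_i$, and
some $\partial=\sum n_i\partial_i$ with all $n_i>0$ is ample. The closure of the
maximal torus contains an affine space with coordinates $\alpha_i$, in which
$\partial_i$ is given by $\alpha_i=0$.

For a cocharacter $\mu$, let $Q_\mu$ be the parabolic subgroup of those $h$ for
which $\lim_{a\to0}\mu(a)\cdot h$ exists. Choose a cocharacter $\lambda_i$ of $G$
with $\langle\alpha_i,\lambda_i\rangle>0$ which is orthogonal to the other simple
roots, and put $Q_i=Q_{\lambda_i}$. For the action of $G\times1$ one has
$\partial_i=G\times^{Q_i}\partial_i'$. The fibre $\partial_i'$ is connected, stable
under $1\times G$, and fixed pointwise by $\lambda_i$. It contains
$\lim_{a\to0}\mu(a)$ for every dominant $\mu$ with $\langle\alpha_i,\mu\rangle>0$.

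Let $\Sigma\subset G^r\times\overline G\times G^r$ be the closure of the set of
points $(y,g,g\cdot y)$ with $g\in G_{\rm ad}$. We claim that
\begin{equation}\label{attract}
(y,\bar g,y')\in\Sigma\ \text{ and }\ \bar g\in\partial_i'
\quad\Longrightarrow\quad y\in Q_i^r .
\end{equation}
Such a point is the limit of a point $(y(a),g(a),g(a)\cdot y(a))$ over a field
$\kappa((a))$. By the Cartan decomposition, $g(a)=k_2\mu(a)k_1^{-1}$ with $k_1,k_2$
integral and $\mu$ dominant. Since $\bar g\in\partial_i'$, we have
$\langle\alpha_i,\mu\rangle>0$ and $k_1(0)\in Q_i$. Both $k_1^{-1}\cdot y(a)$ and its
translate by $\mu(a)$ are integral. Hence every function $f$ with
$f(\mu(a)\cdot y'')=a^nf(y'')$ and $n<0$ vanishes at $k_1(0)^{-1}\cdot y$. This
means that $k_1(0)^{-1}\cdot y\in Q_\mu^r$. As $Q_\mu\subset Q_i$, the claim follows.

\smallskip
\emph{Vanishing on the boundary.} Let $\CF$ be a $G\times1$-equivariant coherent
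sheaf on $\Sigma$ supported on $\partial$. We show that
\begin{equation}\label{boundary}
R\Gamma\big(G,\,R\Gamma(\Sigma,\CF(n\partial))\big)=0\qquad\text{for }n\gg0 .
\end{equation}
After filtering $\CF$, we may assume that the ideal of one $\partial_i$ kills it.
The left side is then $R\Gamma(Q_i,R\Gamma(\CF'(n\partial)))$, where $\CF'$ is the
restriction of $\CF$ to $G^r\times\partial_i'\times G^r$.

Grade functions and sections by $\lambda_i$, so that $f$ has degree $m$ if
$f(\lambda_i(a)\,\cdot)=a^mf$. Functions on $Q_i^r$ have degrees $\geq0$, and
$\lambda_i$ acts trivially on the other two factors. By (\ref{attract}), the
degrees in a \v Cech complex of $\CF'$ are therefore bounded below. The line bundle
$\CO(\partial)$ has constant degree along $\partial_i'$. At the origin of the
affine space above it is generated by $\prod_j\alpha_j^{-n_j}$. Since
$\lambda_i(a)$ acts by $g\mapsto g\lambda_i(a)^{-1}$, this degree is
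$n_i\langle\alpha_i,\lambda_i\rangle>0$. So for $n\gg0$ the cohomology of
$\CF'(n\partial)$ has only positive degrees.

A $Q_i$-module $E$ with only positive degrees has no cohomology. Indeed, the
cochain groups $E\otimes\BF[Q_i]^{\otimes m}$ have only positive degrees for the
conjugation action, while conjugation is trivial on cohomology. This proves
(\ref{boundary}).

\smallskip
\emph{Choice of $U$.} Decompose $\BF[G]=\bigoplus_\chi\BF[G]_\chi$ under the centre
of $G$. The centre acts trivially on $B_0$, so $D=\bigoplus_\chi D_\chi$ as a
module. For all but finitely many $\chi$, the centre has no invariants in
$T\otimes D_\chi$, and we take $U_\chi=0$.

Fix one of the remaining $\chi$. Then $\BF[G]_\chi$ is the space of sections of an
equivariant line bundle on $G_{\rm ad}$. Extend it to a line bundle $\CL$ on the
smooth variety $\overline G$. The extension is equivariant because $G\times G$ is
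connected. The module $D_\chi$ is the increasing union of the modules
$P_n=H^0(\Sigma,\CL(n\partial))$. By Serre's vanishing theorem, for $n\gg0$ the
module $P_n$ is generated by $H^0(\overline G,\CL(n\partial))$, and
$$P_n/P_{n-1}=R\Gamma\big(\Sigma,\ \CL(n\partial)|_{\Sigma\cap\partial}\big).$$
By (\ref{boundary}) there is $n_0$ such that $T\otimes P_n/P_{n-1}$ has no
$G\times1$-cohomology for $n>n_0$. Then $T\otimes D_\chi/P_{n_0}$ has none. Take
$U_\chi=H^0(\overline G,\CL(n_0\partial))$ with $n_0$ large, and
$U=\bigoplus_\chi U_\chi$.
\end{proof}

\subsection{Hochschild homology}

We give our categories their standard dg enhancements. For a small $\BF$-linear dg
category $\mathcal D$ with an automorphism $\Phi$, let $\HH_*(\mathcal D)$ be its
Hochschild homology with coefficients in the diagonal bimodule twisted by $\Phi$.
This is the trace of $\Phi$ on the category of $\mathcal D$-modules. We use the
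following formal properties, for which see \cite{Ke} and \cite[\S\S2--3]{HSS}.

The groups $\HH_*$ are Morita invariant and commute with filtered colimits. Functors
that commute with the automorphisms induce maps on $\HH_*$, and equivariantly
isomorphic functors induce the same map. There are natural associative products
$\HH_m(\mathcal D)\otimes\HH_n(\mathcal D')\to\HH_{m+n}(\mathcal D\otimes\mathcal D')$.
For $\Perf(\BF)$ with the identity automorphism, $\HH_*$ is $\BF$ in degree zero. In
particular, a $\Phi$-equivariant object $Q$ has a class $[Q]\in\HH_0$.

The automorphism $\Phi$ acts on $\CC$, and $\Phi\otimes\Phi$ acts on $\CC^e$. All
functors below are natural in $A$, and hence equivariant.

\begin{lemma}\label{compare}
$\HH_*(\CC)\cong H_*(C_\bullet)$.
\end{lemma}

\begin{proof}
Let $\CT\subset\CC$ consist of the $A\otimes T$ with $T$ tilting. It is an ordinary
linear category, it generates $\CC$, and duality identifies it with its opposite.
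Put $\CA=A\otimes A$. Regard $\CT\otimes\CT$ as the category of $G\times G$-equivariant
modules $\CA\otimes(T_1\boxtimes T_2)$. An equivariant $\CA$-module $M$ defines a
right and a left module over it, namely
$$h_M=\Hom(-,M)\qquad\text{and}\qquad h^M=(-\otimes_\CA M)^{G\times G}.$$
Let $D'$ be $A\otimes\BF[G]$, with $\CA$ acting through $(y,\,g'\cdot\Phi y)$. Then
$h_D$ is the diagonal bimodule of $\CT$, and $h^{D'}$ is its twist by $\Phi$. (This
fixes the side on which we twist.) So $\HH_*(\CC)$ is the homology of
$h_D\otimes^L_{\CT\otimes\CT}h^{D'}$.

For a good $G\times G$-module $E$, the natural map
$$h_{\CA\otimes E}\otimes^L_{\CT\otimes\CT}h^{D'}\longrightarrow(E\otimes D')^{G\times G}$$
is a quasi-isomorphism. For tilting $E$ this is Yoneda's lemma. Both sides are exact
on short exact sequences of good modules, because $\CA$ and $D'$ are good. Both
commute with direct sums and increasing unions. So the assertion follows for dual
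Weyl modules, and then for all good modules.

Now take the bar resolution of $D$. Its $n$-th term $D_n$ consists of the functions of
$(y_0,\dots,y_{n+1},g)$, with $\CA$ acting through $(y_0,\,g\cdot y_{n+1})$. Thus
$D_n=\CA\otimes E_n$, where $E_n=A^{\otimes n}\otimes\BF[G]$ is good. The resolution
splits as a complex of $G\times G$-modules, so $h_{D_\bullet}$ resolves $h_D$. Hence
$\HH_*(\CC)$ is the homology of $(D_\bullet\otimes_\CA D')^{G\times G}$. Use the second
copy of $G$ to make $g'=1$. Then $y_{n+1}=g^{-1}\cdot\Phi y_0$, and this complex
becomes $C_\bullet$.
\end{proof}

For a tilting module $T$, let $\CC_T\subset\CC$ be the thick subcategory generated by
$A\otimes T$. Let $\CC_T^0\subset\CC_T$ consist of the objects whose identity map is
killed by a power of $\fm$. The next two lemmas use that the fixed point of $\Phi$ is
isolated.

\begin{lemma}\label{torsion}
The map $\HH_*(\CC^0_T)\to\HH_*(\CC_T)$ is an isomorphism.
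\end{lemma}

\begin{proof}
We have $\CC_T=\Perf(\CE)$ for the finite $R$-algebra $\CE=(A\otimes\End T)^G$. The
category $\CC_T^0$ contains the Koszul complex of $\CE$ on generators of $\fm$. So its
module category consists of the $\CE$-complexes with $\fm$-power torsion cohomology,
and the right adjoint of the inclusion is $R\Gamma_\fm$. By cyclicity of traces, the
map in question is
$$R\Gamma_\fm\,\HH(\CE,\CE_\Phi)=\HH(\CE,R\Gamma_\fm\CE_\Phi)\longrightarrow\HH(\CE,\CE_\Phi).$$
The left and right actions of a central element on Hochschild homology agree. So
$\HH_*(\CE,\CE_\Phi)$ is killed by all $\Phi f-f$ with $f\in R$, and hence by a power
of $\fm$. The lemma follows.
\end{proof}

\begin{lemma}\label{kunneth}
The external product $\boxtimes:\CC\otimes\CC\to\CC^e$ induces a surjection
$\HH_0(\CC)\otimes\HH_0(\CC)\to\HH_0(\CC^e)$.
\end{lemma}

\begin{proof}
The objects $A^e\otimes(T_1\boxtimes T_2)$ generate $\CC^e$ and have no higher $\Ext$
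groups. So the classes of their endomorphisms span $\HH_0(\CC^e)$. As in the previous
proof, this group is killed by $(\Phi f-f)\otimes1$ and $1\otimes(\Phi f-f)$ for
$f\in R$. Hence it is killed by a power of the maximal ideal of $R\hatotimes R$.
Modulo such a power, every endomorphism is a sum of external products of
endomorphisms. This is clear for $B$ by flat base change from $B_0$, and it follows
for $A$ by applying $q$.
\end{proof}

\subsection{The reproducing formula}

\begin{proof}[Proof of Theorem~\ref{vanishing}]
By Lemma~\ref{compare} we must show that every $\xi\in\HH_n(\CC)$ with $n>0$ is zero.
The category $\CC$ is the filtered union of the $\CC_T$. By Lemma~\ref{torsion},
$\xi$ is therefore the image of some $\xi_0\in\HH_n(\CC_T^0)$.

For $M\in\CC_T^0$ and $M_1\in\CC$, put
$\langle M,M_1\rangle=R\Gamma(G,M\otimes^L_AM_1)$. Since $M\otimes^L_AM_1\in\CC$, this
complex has bounded cohomology, finite over $R$. The cohomology is killed by a power
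of $\fm$. So we get a functor $\CC_T^0\otimes\CC\to\Perf(\BF)$. By
(\ref{nocompletion}) there is a natural isomorphism
\begin{equation}\label{rankone}
M*(M_1\boxtimes M_2)\cong\langle M,M_1\rangle\otimes_\BF M_2\qquad(M_2\in\CC).
\end{equation}
In particular $*$ defines a functor $\CC_T^0\otimes\CC^e\to\CC$.

Let $P$ be the module attached to $T$ by Proposition~\ref{kernel}. It is an
equivariant object of $\CC^e$. By part (b) of that proposition, the equivariant map
$M*P\to M*D=M$ is an isomorphism for $M=A\otimes T$. Hence it is one for all
$M\in\CC_T$. It follows that $\xi=\xi_0*[P]$.

By Lemma~\ref{kunneth} we can write $[P]=\sum_ja_j\boxtimes b_j$ with
$a_j,b_j\in\HH_0(\CC)$. Now (\ref{rankone}) gives
$$\xi=\sum_j\langle\xi_0,a_j\rangle\,b_j .$$
Each coefficient lies in $\HH_n(\Perf(\BF))=0$. So $\xi=0$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
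Let $A$, $\Phi$ and $C_\bullet$ be as in Section~\ref{pres}. Each $C_n$ is a direct
summand of a flat base change of some $\CO[G^m]^G$. So $C_n$ is flat over $\CO$. By
(I1), the complex $C_\bullet/\varpi$ is the one attached to $A/\varpi$. By
Lemma~\ref{isolated} and condition (i), Theorem~\ref{vanishing} applies to $A/\varpi$.
The exact sequence
$$0=H_1(C_\bullet/\varpi)\longrightarrow\CH\stackrel{\varpi}{\longrightarrow}\CH$$
shows that $\CH$ is flat over $\CO$. By Proposition~\ref{generic} it is then reduced.

The ring $\CH$ is of finite type over $\CO$, and hence excellent. So its completion
$R_X$ (Proposition~\ref{presentation}) is flat and reduced. By flatness
$\dim R_X=1+\dim R_X/\varpi$. The remaining assertions follow from
Proposition~\ref{special} and the topological Nakayama lemma.
\end{proof}

For the counterexample we use Chenevier's determinants \cite{Ch}. By \cite{EM}, the
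$\GL_n$-pseudocharacters are the $n$-dimensional determinants. The
$\SL_n$-pseudocharacters are those determinants which take the value $1$ on the group.
This is because
$$\CO[\SL_n^m]^{\SL_n}=\CO[\GL_n^m]^{\GL_n}/(\det g_i-1),$$
as one sees from the Koszul complex of the $\det g_i-1$, whose terms are acyclic
by~(I1).

\begin{proof}[Proof of Theorem~\ref{counter}]
Let $X$ be a supersingular elliptic curve. Enlarge $k$ until its Frobenius
endomorphism is an integer $u\equiv1\pmod{\ell^2}$, and let $e\geq2$ be the
$\ell$-adic valuation of $u-1$. Here $\Gamma\cong\BZ_\ell^2$ is the Tate module. We
write it multiplicatively, with basis $a,b$, so that $t\gamma t^{-1}=\gamma^u$. The
ring $R_X$ is noetherian, since $\Gamma\rtimes\widehat\BZ$ is topologically finitely
generated.

\smallskip
\emph{Step 1: if $R_X$ is flat, then the universal determinant factors through
$\pi_1(X)^\ab$.} A flat $R_X$ embeds in the product of the local artinian quotients
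$\Lambda$ of $R_X[1/\ell]$. Each $\Lambda$ is finite over $\BQ_\ell$. Over $\Lambda$ a
determinant is determined by its trace $\Tr$. So it suffices to show that
$\Tr(\gamma t^m)$ depends only on $m$ and on the class of $\gamma$ modulo
$\Gamma^{\ell^e}$.

The residue field of $\Lambda$ gives an $\ell$-dimensional representation $\rho$ over
$\Qbar$ with $\det\rho=1$. The characters of $\Gamma$ occurring in $\rho$ are permuted
by $\chi\mapsto\chi^u$. So their orders are powers of $\ell$, and one of order
$\ell^{e+j}$ with $j>0$ has $\ell^j$ conjugates. If such a $\chi$ occurs, then $j=1$
and
$$\det\rho|_\Gamma=\chi^{1+u+\dots+u^{\ell-1}} .$$
The exponent has valuation one, so this is not trivial. Hence all the characters are
trivial on $\Gamma^{\ell^e}$.

For $\gamma\in\Gamma^{\ell^e}$, the characteristic polynomial of $\gamma$ over $\Lambda$
thus divides $(Y-1)^c$, for a constant $c$. The Cayley--Hamilton identity gives
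$\Tr((\gamma-1)^cg)=0$ for all $g$. By continuity, $\gamma\mapsto\Tr(\gamma t^m)$ is
then a polynomial function on each coset of $\Gamma^{\ell^e}$ in $\BZ_\ell^2$.
Conjugation by $t$ preserves each coset and shows that the polynomial is invariant
under scaling by $u$. Since $u$ is not a root of unity, the polynomial is constant.

\smallskip
\emph{Step 2: the universal determinant does not factor through $\pi_1(X)^\ab$.}
Consider the finite quotient $\Delta=(\BZ/\ell^{e+1})^2\rtimes\BZ/\ell$ of $\pi_1(X)$. It
has $\Delta^\ab=(\BZ/\ell^e)^2\times\BZ/\ell$. The universal ring for
$\ell$-dimensional determinants of $\Delta$ over $\BZ_\ell$ is
$$U(\Delta)=\big((\BZ_\ell[\Delta]^{\otimes\ell})^{S_\ell}\big)^\ab ,$$
see \cite[\S1]{Ch}. It is finite over $\BZ_\ell$, and local because $\Delta$ is an
$\ell$-group. The determinant $g\mapsto g^{\otimes\ell}$ makes it an algebra over the
local ring $\BZ_\ell[\Delta^\ab]$, whose augmentation ideal we call $J$. The same
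holds for $U(\Delta^\ab)$, and $U(\Delta)\to U(\Delta^\ab)$ is onto.

Define $\nu:\Delta\to\BZ/\ell$ by $\nu(a)=1$ and $\nu(b)=\nu(t)=0$. It grades both rings
by $\BZ/\ell$, and $\BZ_\ell[\Delta^\ab]$ acts in degree zero. The degree one part
$U(\Delta^\ab)_1$ has a basis indexed by the multisets of $\ell$ elements of
$\Delta^\ab$ on which $\nu$ sums to $1$. The group $\Delta^\ab$ acts on them by
translation.

This action is free. Indeed, a multiset with non-trivial stabilizer is a coset of a
subgroup of order $\ell$. Since $e\geq2$, the map $\nu$ kills that subgroup, and so
its sum over the coset is $0$. Thus $U(\Delta^\ab)_1$ is a free
$\BZ_\ell[\Delta^\ab]$-module. The kernel $K$ of $U(\Delta)_1\to U(\Delta^\ab)_1$ is
therefore a direct summand of $U(\Delta)$.

The module $K$ contains $\Tr(ab^{\ell^e})-\Tr(a)$. Let $\chi$ be a character of
$(\BZ/\ell^{e+1})^2$ with $\chi(a)=1$ and $\chi(b)$ of order $\ell^{e+1}$. On the
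representation of $\Delta$ induced from $\chi$, this element takes the value
$\ell(\chi(b)^{\ell^e}-1)\neq0$. So $K\neq0$, and $K/JK\neq0$ by Nakayama's lemma.

Hence $U(\Delta)/J\to U(\Delta^\ab)/J$ is not injective. These two rings are universal
for $\SL_\ell$-pseudocharacters of $\Delta$ and of $\Delta^\ab$. So the pseudocharacter
of $\Delta$ over $U(\Delta)/J$ does not factor through $\Delta^\ab$. It is induced by
a homomorphism $R_X\to U(\Delta)/J$, and this completes Step~2. By Step~1, the ring
$R_X$ is not flat.
\end{proof}

\end{document}
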